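# Counting Query Answers Without an Arity Bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen and Mengel proved that, for existential positive formulas of bounded arity, every fixed-parameter tractable case of counting answers is explained by their ♯-logic. We remove the arity bound. Once the relations are split by degree, ♯-logic counts the answers with tables of size $N^{O(1+w\sqrt{\log w})}$, where $N$ is the size of the structure and $w$ is a submodular width associated with the formula. A converse reduction gives a trichotomy for all recursively enumerable classes of existential positive formulas. In particular, counting homomorphisms is fixed-parameter tractable for every class of hypergraphs of bounded submodular width, which had been open. The underlying result is that adaptive width $a$ forces #-submodular width $O(a\sqrt{\log a})$. This bound is optimal.

## I. Introduction

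### A. Overview

For a class $\Phi$ of formulas, $\mathsf{count}(\Phi)$ is the problem of computing the number of answers to a formula $\phi\in\Phi$ on a finite structure. The parameter is $\phi$. Chen and Mengel [8] introduced *♯-logic*, whose sentences take integer values, as a language for algorithms that solve this problem.

Their main theorem concerns classes of existential positive formulas of bounded arity. It says that if $\mathsf{count}(\Phi)$ is fixed-parameter tractable, then the formulas of $\Phi$ can be compiled into ♯-sentences of bounded width, assuming $\mathrm{FPT}\ne\mathrm W[1]$. They call this conclusion the *counting condition*.

The theorem is false without the arity bound. The atoms $R_n(x_1,\dots,x_n)$ are easy to count, but every representation of the $n$th atom has width at least $n$. This article determines the tractable classes for arbitrary arity and gives the form of the counting condition that explains all of them.

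### B. Background: complexity

In bounded arity, $\mathsf{count}(\Phi)$ obeys a trichotomy [6, 7]. The unbounded case was posed as an open problem in [6].

For the decision problem, Marx [21] showed that a class of hypergraphs is fixed-parameter tractable exactly when it has bounded submodular width. His hardness proof assumes the Exponential Time Hypothesis (ETH). Following reported refutations of ETH, Lanzinger [17] obtained the same characterization from $\mathrm{FPT}\neq\mathrm W[1]$. We do not use ETH.

Marx's algorithm may cover one solution by several tree decompositions, so it does not count. Counting is tractable under bounded fractional hypertree width [13], and there are extensions to quantified variables [11]. However, bounded submodular width is strictly more general [20, 21]. Whether it suffices for counting has remained open even for quantifier-free conjunctions [4, 17]. The closest result is due to Lanzinger [17], who settled such conjunctions when the incidence degeneracy or the independence number is bounded.

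### C. Background: width

The adaptive, submodular and #-submodular widths of a hypergraph satisfy
$$\mathrm{adw}\le\mathrm{subw}\le\#\mathrm{subw}.$$
The last was introduced in [1] as an exponent that counting algorithms can achieve. Marx [21] proved $\mathrm{subw}=O(\mathrm{adw}^4)$, but no general bound on $\#\mathrm{subw}$ in terms of $\mathrm{subw}$ was known [17]. Both inequalities can be strict on graphs [5, 18], where the three widths agree up to a factor of two.

### D. Contributions

We associate a width $w$ with each existential positive formula and prove the following.

1. **Representation.** Split the relations of a structure by degree. Then a ♯-sentence depending only on the formula counts the answers, and its subformulas have tables of size $N^{O(1+w\sqrt{\log w})}$, up to a factor depending on the formula.
2. **Hardness.** Every binary constraint satisfaction problem with at most $cw/\log w$ constraints reduces to counting the answers, with a fixed polynomial blow-up. Here $c>0$ is an absolute constant. The corresponding reduction in [21] loses a fourth root.
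3. **Classification.** The trichotomy of [6, 7] and the main theorem of [8] extend to arbitrary arity.
4. **Widths.** We have $\#\mathrm{subw}=O(\mathrm{adw}\sqrt{\log\mathrm{adw}})$, and this is optimal even with $\mathrm{subw}$ on the left. The ratio $\#\mathrm{subw}/\mathrm{subw}$ is unbounded, and we determine its growth up to a factor $\sqrt{\log\log\mathrm{subw}}$.

### E. Discussion

Several ideas come from earlier work.

- Splitting relations by degree is due to Joglekar and Ré [14]. Our *degree width* is a variant of their m-width (see also [5]).
- Lemma 5.2 adapts Marx's rounding of fractional separators [21, Section 5]. The new point is that the rounding only needs information about one hyperedge at a time, and needs no submodularity.
- Rounding losses that depend on the optimum, instead of the size of the graph, appear in [12, 16].
- Lanzinger [17] uses minimax to pass from adaptive width to fractional separators. He also splits values into digits in a hardness proof.

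We do not decide whether counting is possible in time $N^{w+o(1)}$, as asked in [2, 5], or even in time $N^{O(w)}$. Our examples show that neither bound can be reached by bounding #-submodular width.

## II. Preliminaries

We write $\log x$ for $\log_2\max\{x,2\}$. Constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute. The letter $f$ denotes a computable function, which may change between occurrences.

### A. Logic

Structures are finite and nonempty. Relations have positive arity and are given as lists of tuples. The size of $\mathbf B$ is $N=\|\mathbf B\|=1+|B|+\sum_R|R^{\mathbf B}|$.

An *ep-formula* is built from atoms using $\wedge,\vee,\exists$. A *pp-formula* is an ep-formula without $\vee$. As in [8], a formula $\phi$ comes with a set $S$ of *liberal* variables containing its free variables. The set $\phi(\mathbf B)$ of *answers* consists of the satisfying assignments $S\to B$.

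A pp-formula is identified with a pair $(\mathbf A,S)$. Its answers are the restrictions to $S$ of the homomorphisms $\mathbf A\to\mathbf B$. It is a *core* if every endomorphism of $\mathbf A$ fixing $S$ pointwise is bijective. Every pp-formula is equivalent to a core.

Two formulas are *counting equivalent* if they have equally many answers on every structure. We use two published facts.

- The pp-formulas $(\mathbf A,S)$ and $(\mathbf A',S')$ are counting equivalent if and only if there are homomorphisms in both directions, mapping $S$ onto $S'$ and $S'$ onto $S$ [7, Theorem 5.4].
- The counting functions of pp-formulas that are pairwise not counting equivalent are linearly independent over $\mathbb Q$. This is the *independence theorem* of [8].

Write an ep-formula $\phi$ as a disjunction of pp-formulas, apply inclusion–exclusion, and merge counting equivalent summands. This computes an identity
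$$|\phi(\mathbf B)|=\sum_i c_i\,|\phi_i(\mathbf B)|\qquad\text{for all }\mathbf B,\tag{1}$$
where the $c_i$ are nonzero integers and the $\phi_i$ are cores that are pairwise not counting equivalent. We call the $\phi_i$ the *terms* of $\phi$. By the two facts, they are unique up to renaming variables.

### B. Frames

A *frame* $H=(G,\mathcal E)$ consists of a graph $G$ on a finite set $V$ and a family $\mathcal E$ of nonempty cliques covering $V$. The members of $\mathcal E$ are its *scopes*. A hypergraph is a frame whose graph is its primal graph.

For a set function $h$ on $V$, the *$h$-width* is the minimum, over tree decompositions of $G$, of the largest value of $h$ on a bag. We use the following suprema of $h$-widths.

- $\mathrm{adw}(H)$ ranges over *fractional independent sets*. These are the maps $\mu:V\to\mathbb R_{\ge0}$ with $\mu(e)=\sum_{v\in e}\mu(v)\le1$ for all scopes $e$.
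- $\mathrm{subw}(H)$ ranges over the monotone $h$ with $h(\emptyset)=0$ and $h(e)\le1$ for all scopes $e$, such that
$$h(X\cup Y)+h(X\cap Y)\le h(X)+h(Y)\tag{2}$$
for all $X,Y$.
- $\#\mathrm{subw}(H)$ is defined in the same way, except that (2) is required only when $X\cap Y$ is contained in a scope.

These widths are at least $1$ if $V\neq\emptyset$, and are $0$ otherwise. Recall that every clique of $G$ lies in a bag of every tree decomposition.

### C. The width of a formula

Let $\psi=(\mathbf A,S)$ be a pp-formula. An *$\exists$-component* is a connected component of the Gaifman graph of $\mathbf A$ after deleting $S$. Its *frontier* is its set of neighbours in $S$.

The frame $H(\psi)$ has vertex set $A$. Its scopes are the variable sets of atoms and all singletons. Its graph $G$ is the Gaifman graph with each frontier made into a clique. Frontiers are not added as scopes. The *contracted frame* $H^c(\psi)$ has graph $G[S]$, and its scopes are the nonempty sets $e\cap S$.

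For an ep-formula $\phi$ with terms $\phi_i$, put
$$w(\phi)=\max_i\mathrm{subw}(H(\phi_i)),\qquad w^c(\phi)=\max_i\mathrm{subw}(H^c(\phi_i)).$$
Extending a set function on $S$ by $X\mapsto h(X\cap S)$ shows that $w^c\le w$.

In arity at most $r$, the submodular width lies between $(\mathrm{tw}(G)+1)/r$ and $\mathrm{tw}(G)+1$. So in bounded arity, boundedness of $w$ and of $w^c$ amounts to the *tractability* and *contraction* conditions of [8], applied to the terms.

## III. ♯-logic over degree expansions

### A. Load

A ♯EP-formula $\psi$ assigns an integer to each assignment of its free variables. It is built as follows [8].

- $C(\theta,L)$ is the $0/1$ value of an ep-formula $\theta$, viewed as a function of the variables $L\supseteq\mathrm{free}(\theta)$.
- $PX\,\psi$ sums over the variables in $X$, which become *closed*.
- $EX\,\psi$ adds the variables in $X$ as dummy free variables.
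- Integers are formulas. So are sums and products of formulas with the same free variables.

A closed variable may not be closed again or added by $E$, and the factors of a product must close disjoint sets of variables. The value of a sentence $\psi$ on $\mathbf B$ is written $[\mathbf B,\psi]$.

The *table* of a subformula is the set of assignments to its free variables on which it is true or nonzero. The *load* of $\psi$ on $\mathbf B$ is the largest size of a table. The *♯-load* is the same maximum taken over ♯-subformulas only. Width $k$ implies load at most $|B|^k$, so bounded width is a special case of polynomial load.

**Observation 3.1.** *The value $[\mathbf B,\psi]$ can be computed in time $f(\psi)$ times a fixed polynomial in $N$ and the load.*

Indeed, compute the tables and their values bottom-up. Each step is a join, projection, union or extension by dummy variables. It takes time polynomial in $N$ and in the sizes of its input and output tables.

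### B. Degree expansions

Fix $m\ge1$, and let $R$ be a set of at most $N$ assignments on a set $e$. The *type* of $t\in R$ is the map $\tau:2^e\to\{0,\dots,m\}$ given by
$$\tau(X)=\Big\lfloor m\log_N\big|\{t'\in R: t'|_X=t|_X\}\big|\Big\rfloor .$$
Types are nonincreasing under inclusion. For each nonincreasing $\tau$, the *degree class* $R^\tau$ consists of the members of $R$ of type $\tau$. Put
$$g^\tau(X)=(\tau(\emptyset)-\tau(X))/m.$$

**Lemma 3.2.** *For $X\subseteq Y\subseteq e$, an assignment on $X$ has at most $N^{g^\tau(Y)-g^\tau(X)+1/m}$ extensions in the projection of $R^\tau$ to $Y$.*

*Proof.* If there is an extension, then fewer than $N^{(\tau(X)+1)/m}$ members of $R$ agree with the assignment. Each extension accounts for at least $N^{\tau(Y)/m}$ of them. ∎

Let $\phi$ be an ep-formula, and let $m\geq1$ bound the number of variables in each term. For each term we define two families of relations.

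- For a scope $e$ of its frame, $R_e$ is the set of assignments $e\to B$ satisfying all atoms whose variable set is $e$.
- For a scope $e'$ of its contracted frame, $R^c_{e'}$ is the intersection of the projections to $e'$ of those $R_e$ with $e\cap S=e'$.

Each of these has at most $N$ members. The *degree expansion* $\mathbf B^\phi$ is $\mathbf B$ together with all their degree classes. Its signature depends only on $\phi$, and sorting computes it in time $f(\phi)N\log^{O(1)}N$.

A class $\Phi$ satisfies the *degree counting condition* if there are a constant $k$ and an algorithm with the following property. It maps each $\phi\in\Phi$ to a ♯EP-sentence that, for every $\mathbf B$, has value $|\phi(\mathbf B)|$ and load at most $f(\phi)N^k$ on $\mathbf B^\phi$.

## IV. Main theorems

### A. Statements

**Theorem 4.1 (Representation).** *There is an algorithm that maps each ep-formula $\phi$ to a ♯EP-sentence $\psi$ with $[\mathbf B^\phi,\psi]=|\phi(\mathbf B)|$ for all $\mathbf B$. Writing $w=w(\phi)$ and $w^c=w^c(\phi)$, its load and ♯-load on $\mathbf B^\phi$ are at most*
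$$f(\phi)N^{O(1+w\sqrt{\log w})}\quad\text{and}\quad f(\phi)N^{O(1+w^c\sqrt{\log w^c})},$$
*respectively. Hence the answers can be counted in time $f(\phi)N^{O(1+w\sqrt{\log w})}$.*

A *binary CSP on a graph $\Gamma$* has the vertices of $\Gamma$ as variables and one binary constraint for each edge. We assume that $\Gamma$ has no isolated vertices.

**Theorem 4.2 (Reduction).** *There is a constant $C$ with the following property. Let $\phi$ be an ep-formula and let $\Gamma$ have $k\geq1$ edges.*

- *If $k\le w(\phi)/(C\log w(\phi))$, then binary CSPs on $\Gamma$ with domain size $n$ can be decided in time $f(\phi,\Gamma)n^C$ with an oracle for $|\phi(\cdot)|$.*
- *If $k\le w^c(\phi)/(C\log w^c(\phi))$, then their solutions can be counted in the same way.*

**Theorem 4.3 (Trichotomy).** *Let $\Phi$ be a recursively enumerable class of ep-formulas. Reductions below are fixed-parameter Turing reductions.*

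1. *If $w$ is bounded on $\Phi$, then $\mathsf{count}(\Phi)$ is fixed-parameter tractable.*
2. *If $w^c$ is bounded and $w$ is not, then $\mathsf{count}(\Phi)$ is interreducible with $p$-Clique.*
3. *If $w^c$ is unbounded, then $p$-#Clique reduces to $\mathsf{count}(\Phi)$.*

**Corollary 4.4.** *Assume $\mathrm{FPT}\ne\mathrm W[1]$. For a recursively enumerable class $\Phi$ of ep-formulas, the following are equivalent:*

- *$\mathsf{count}(\Phi)$ is fixed-parameter tractable;*
- *$w$ is bounded on $\Phi$;*
- *$\Phi$ satisfies the degree counting condition.*

*In particular, counting homomorphisms from structures whose hypergraphs lie in a recursively enumerable class is fixed-parameter tractable exactly when that class has bounded submodular width.*

**Theorem 4.5 (Widths).**

1. *Every frame of adaptive width $a$ has #-submodular width $O(a\sqrt{\log a})$.*
2. *There are hypergraphs of arbitrarily large adaptive width $a$ whose submodular width is $\Omega(a\sqrt{\log a})$.*
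3. *There are hypergraphs of arbitrarily large submodular width $w$ whose #-submodular width is $\Omega\big(w\sqrt{\log w/\log\log w}\big)$.*

### B. Overviews of the proofs

Degree classes partition the solutions, so they can be counted separately. The task is to find a good tree decomposition for each part using only its degrees.

Section V introduces *degree width*, which measures how well this can be done, and bounds it by adaptive width. Section VI bounds it by the value of a concurrent flow, and uses that flow to embed constraint graphs. Section VII gives the examples for Theorem 4.5. Section VIII assembles the main theorems.

## V. Degree width

Fix a frame $H=(G,\mathcal E)$ with $V\ne\emptyset$. A *profile* $g$ consists of a monotone function $g_e:2^e\to[0,1]$ with $g_e(\emptyset)=0$ for each scope $e$.

A *derivation* is a sequence of steps $(v_i,e_i,Z_i)$ such that the vertices $v_i$ are distinct, $v_i\in e_i\in\mathcal E$, and $Z_i\subseteq e_i\cap\{v_1,\dots,v_{i-1}\}$. The $i$th step costs
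$$g_{e_i}(Z_i\cup\{v_i\})-g_{e_i}(Z_i).$$

Let $b(X)=b_g(X)$ be the least total cost of a derivation whose vertices include $X$. The function $b$ is monotone, and it is at most $1$ on singletons. It is also subadditive: concatenate two derivations and omit repeated vertices. The *degree width* $\mathrm{dw}(H)$ is the supremum of the $b_g$-width over all profiles.

We have
$$\#\mathrm{subw}(H)\le\mathrm{dw}(H).\tag{3}$$
To see this, let $h$ be admissible for $\#\mathrm{subw}$, and let $g_e$ be its restriction to $2^e$. Apply (2) to $\{v_1,\dots,v_{i-1}\}$ and $Z_i\cup\{v_i\}$, which intersect in $Z_i$. It shows that each step increases $h$ by at most its cost. Thus $h\le b_g$.

### A. Threshold cuts

Fix a profile. For a length function $\ell:V\to\mathbb R_{\ge0}$, put
$$\|\ell\|=\max_\mu\sum_v\mu(v)\ell(v),$$
where $\mu$ ranges over the fractional independent sets.

**Lemma 5.1.** *Let $U\subseteq V$ be linearly ordered. There is a fractional independent set $y$ such that $b(U')\le y(U')$ whenever $U'\subseteq U$ contains, with each of its vertices, all earlier neighbours of that vertex in $U$.*

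*Proof.* For $v\in U\cap e$, let $e_v$ be the set of vertices of $U\cap e$ preceding $v$. Put
$$y(v)=\min_{e\ni v}\big(g_e(e_v\cup\{v\})-g_e(e_v)\big)$$
on $U$, and $y=0$ elsewhere. Telescoping gives $y(e)\le g_e(e\cap U)\le1$.

List $U'$ in order, using for each $v$ a minimizing scope $e$ and the set $e_v$. Since $e_v$ consists of earlier neighbours of $v$, this is a derivation. Its cost is $y(U')$. ∎

**Lemma 5.2.** *Let $p:V\to\mathbb R$ satisfy $|p(u)-p(v)|\le\ell(u)+\ell(v)$ on the edges of $G$. Put $U_\theta=\{v:|p(v)-\theta|\le\ell(v)\}$. Then*
$$\int_{\mathbb R}b(U_\theta)\,d\theta\le44\|\ell\|.$$

*Proof.* We may assume $\ell>0$, by adding a constant to $\ell$ and letting it tend to zero. Let $\lambda_v$ be the power of two in $[2\ell(v),4\ell(v))$, and let $a_v=\lfloor p(v)/\lambda_v\rfloor$. Define the interval
$$J_v=\begin{cases}\lambda_v\cdot[a_v-5,\,a_v+6]&\text{if $a_v$ is even},\\ \lambda_v\cdot[a_v-4,\,a_v+5]&\text{if $a_v$ is odd}.\end{cases}$$
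It contains all points within $4\lambda_v$ of $p(v)$, and only points within $6\lambda_v$ of $p(v)$.

We claim that adjacent vertices $u,v$ have nested intervals. Note that $|p(u)-p(v)|\le(\lambda_u+\lambda_v)/2$.

- If $\lambda_v\le\lambda_u/2$, then $J_v$ lies within $(3/4+3)\lambda_u$ of $p(u)$. So $J_v\subseteq J_u$.
- If $\lambda_u=\lambda_v$, then $|a_u-a_v|\le1$. Either the intervals coincide, or the even one contains the odd one.

Order $V$ by nonincreasing length of $J_v$, and take $y$ from Lemma 5.1. By the claim, the set $\{v:\theta\in J_v\}$ is closed under earlier neighbours. It also contains $U_\theta$. Therefore
$$\int b(U_\theta)\,d\theta\le\sum_vy(v)|J_v|\le44\sum_vy(v)\ell(v)\le44\|\ell\|.\qquad∎$$

### B. Balanced separators

A pseudometric $\rho$ is a *cut mixture* if $\rho(u,v)=\Pr[\xi(u)\ne\xi(v)]$ for some random map $\xi$ into $\{-1,1\}$.

We use the structure theorem of Arora, Rao and Vazirani [3, Theorem 1]. It says that for every $c>0$ there is $c'>0$ with the following property. Suppose that the squared distances of $m$ unit vectors satisfy the triangle inequality and have average at least $c$. Then there are two sets of at least $c'm$ of the vectors at squared distance at least $c'/\sqrt{\log m}$ from each other.

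**Lemma 5.3.** *There is $c_1>0$ with the following property. Let $\rho\le1$ be a pseudometric on $m$ points, and let $\pi$ be a distribution with $\mathbb E_{\pi\times\pi}\,\rho\ge1/16$. Then there are two sets of measure at least $c_1$ at distance at least $c_1/\log m$. If $\rho$ is a cut mixture, the distance can be made at least $c_1/\sqrt{\log m}$.*

*Proof.* Replace each point $x$ by $\lfloor1000m\pi(x)\rfloor$ copies. The uniform distribution on the copies induces a distribution that is at most $2\pi$ pointwise and within $1/1000$ of $\pi$ in total variation. So it suffices to treat the uniform distribution with average distance at least $1/20$.

For a cut mixture, the random variables $\xi(u)$ are unit vectors in $L^2$ with squared distances $4\rho$. The structure theorem applies.

For general $\rho$ we grow balls, as in [19]. Let $\delta=1/(K\log m)$ for a large constant $K$. Choose a remaining point. Among the remaining points, consider the balls around it of radii $0,\delta,2\delta,\dots$, and stop at the first ball whose successor is at most $1.01$ times as large. Declare this ball a cluster, delete its successor, and repeat.

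Each growth stops after $O(\log m)$ steps, so the clusters have diameter at most $0.01$ if $K$ is large. They are more than $\delta$ apart and have total measure at least $0.99$. Since the average distance is at least $1/20$, no cluster has measure above $0.98$. Collect clusters in decreasing order of size until their measure reaches $0.01$. The remaining clusters also have measure at least $0.01$. ∎

Let $\pi$ be a distribution on $V$. A *$\pi$-spread of weight $\sigma$* consists of a length function $\ell$ with $\|\ell\|\le\sigma$ and a pseudometric $\rho\le1$ on $V$ such that

- $\rho(u,v)\le\ell(u)+\ell(v)$ on the edges of $G$, and
- $\mathbb E_{u,v\sim\pi}\min\{1,\rho(u,v)+\ell(u)+\ell(v)\}\ge1/8$, for independent $u$ and $v$.

**Lemma 5.4.** *There is $c>0$ with the following property. Given a $\pi$-spread of weight $\sigma\ge1$, there is a set $U$ with $b(U)=O(\sigma\log\sigma)$ such that every component of $G-U$ has measure at most $1-c$. If $\rho$ is a cut mixture, we can achieve $b(U)=O(\sigma\sqrt{\log\sigma})$.*

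*Proof.* Let $\kappa(x)$ be $\log x$ in the first case and $\sqrt{\log x}$ in the second. Put $r=1/(K\kappa(\sigma))$ for a large constant $K\ge1000$.

Let $U^*=\{v:\ell(v)>r\}$. Lemma 5.1, applied to any order of $U^*$, gives $b(U^*)\le\sigma/r$. If every component of $G-U^*$ has measure at most $0.99$, we are done. Otherwise let $D$ be the component of measure above $0.99$.

Choose a maximal set $Q\subseteq D$ with pairwise $\rho$-distances greater than $10r$. We claim that $|Q|\le2\sigma/r$, and may assume $|Q|\ge2$.

For $q\in Q$, follow an induced path in $D$ from $q$ to another point of $Q$. Stop at the first vertex at distance greater than $2r$ from $q$, and call the resulting path $P_q$. Edges within $D$ have $\rho$-length at most $2r$, so $P_q$ stays within $4r$ of $q$. Hence different paths $P_q$ are disjoint and nonadjacent. Also $2\ell(P_q)>2r$, by the triangle inequality.

A scope is a clique, so it meets at most one of these paths, in at most two vertices. Giving weight $1/2$ to each of their vertices therefore defines a fractional independent set. Thus $|Q|r/2\le\sigma$, as claimed.

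Condition $\pi$ on $D$, and move each point to a nearest point of $Q$. Points move by at most $10r$. The average distance is now at least
$$1/8-0.02-2r-20r\ge1/16.$$
Apply Lemma 5.3 and take preimages. We obtain $X,Y\subseteq D$ of $\pi$-measure at least $0.99c_1$ with
$$\rho(X,Y)\ge\frac{c_1}{\kappa(2\sigma/r)}-20r\ge r.$$
The last inequality holds for large $K$, because $\kappa(2\sigma/r)=O(\log K)\,\kappa(\sigma)$.

Apply Lemma 5.2 to $p(v)=\rho(v,X)$. Some $\theta\in[0,r]$ has $b(U_\theta)\le44\sigma/r$. Along any path from $X$ to $Y$, consecutive intervals $[p(v)-\ell(v),p(v)+\ell(v)]$ intersect, so these intervals cover $[0,r]$. Hence $U_\theta$ meets every such path. Each component of $G-U_\theta$ thus misses $X$ or $Y$. ∎

### C. Decompositions

**Lemma 5.5.** *Suppose that for every distribution $\pi$ there is a set $U$ with $b(U)\le K$ such that every component of $G-U$ has measure at most $1-c$. Then the $b$-width is at most $(K+1)(1+1/c)$.*

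*Proof.* Put $M=(K+1)/c$. Let $X$ be a connected set, and let $W$ be its set of neighbours outside $X$. We show by induction on $|X|$ that if $b(W)\le M$, then $G[X\cup W]$ has a decomposition of $b$-width at most $M+K+1$ whose root bag contains $W$. Applying this to the components of $G$ proves the lemma.

Take an optimal derivation for $W$. Let $\nu(v)$ be the cost of the step of $v$, or zero if there is no such step. Choose $U$ for the distribution $\nu/b(W)$, or take $U=\emptyset$ if $b(W)=0$. Then every component $D$ of $G-U$ has $\nu(D)\le(1-c)M$. Moreover,
$$b(U\cup(W\cap D))\le b(U)+\nu(D).\tag{4}$$
For this, append to a derivation for $U$ the steps whose vertices lie in $D$, omitting repetitions. Each such step refers only to earlier neighbours of its vertex, and these lie in $D\cup U$.

Choose $v_0\in X$, and take the root bag $W\cup(U\cap X)\cup\{v_0\}$. Its cost is at most $M+K+1$.

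Each component $X'$ of $X\setminus(U\cup\{v_0\})$ lies in some component $D$ of $G-U$. Its neighbours lie in the root bag, and also in $U\cup\{v_0\}\cup(W\cap D)$. By (4), they have cost at most $K+1+(1-c)M=M$. Attach to the root the decompositions given by induction. ∎

**Proposition 5.6.** *If $a=\mathrm{adw}(H)$, then $\mathrm{dw}(H)=O(a\sqrt{\log a})$.*

*Proof.* Fix $\pi$. Call $U$ *balanced* if every component of $G-U$ has measure at most $1/2$. Every tree decomposition has a balanced bag. So for each fractional independent set $\mu$, some balanced $U$ has $\mu(U)\le a$. By minimax, there is a random balanced $U$ with $\mathbb E\,\mu(U)\le a$ for all such $\mu$.

Put $\ell(v)=\Pr[v\in U]$, so that $\|\ell\|\le a$. Give $U$ the sign $+1$, and give the components of $G-U$ independent uniform signs. Let $\rho$ be the resulting cut mixture. Adjacent vertices outside $U$ have equal signs, so $\rho(u,v)\le\ell(u)+\ell(v)$ on edges.

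Let $q(u,v)$ be the probability that no component of $G-U$ contains both $u$ and $v$. Then
$$q(u,v)\le\min\{1,\,2\rho(u,v)+\ell(u)+\ell(v)\},$$
and balance gives $\mathbb E_{\pi\times\pi}\,q\ge1/2$. Thus $(\ell,\rho)$ is a $\pi$-spread of weight $a$. Apply Lemmas 5.4 and 5.5 to each profile. ∎

## VI. Routing

A *partial routing* consists of independent, identically distributed vertices $u,v$, an event $\Omega$, and, on $\Omega$, a random path $P$ from $u$ to $v$ in $G$. Paths may have a single vertex, and we allow extra randomness. The *congestion* is
$$\max_{e\in\mathcal E}\mathbb E\big[1_\Omega\,|P\cap e|\big].$$
If $\Omega$ is certain, we speak of a *routing*.

Let $1/\gamma$ be the least congestion of a routing. It is attained by compactness, and it is positive. A constant one-vertex path shows that $\gamma=\gamma(H)\ge1$.

The next proof routes through a random intermediate vertex, as in [23].

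**Lemma 6.1.** *A partial routing with $\Pr[\Omega]\ge7/8$ has congestion at least $1/(8\gamma)$.*

*Proof.* Let $\pi$ be the distribution of the ends. Let $\alpha(u,z)$ be the probability of $\Omega$ given the ends $u,z$. By Markov's inequality, the set
$$X=\Big\{u:\sum_z\pi(z)\alpha(u,z)\ge3/4\Big\}$$
has measure at least $1/2$.

Draw $u,v$ independently from $\pi$ conditioned on $X$. Then draw $z$ with probability proportional to $\pi(z)\alpha(u,z)\alpha(v,z)$. The normalizing sum is at least $1/2$, since $\alpha\alpha'\ge\alpha+\alpha'-1$.

Join $u$ to $z$ and $v$ to $z$ by paths drawn from the partial routing, conditioned on $\Omega$ and on those ends. Shorten the resulting walk to a path. Each half uses a given pair $(x,z)$ with probability at most $4\pi(x)\pi(z)\alpha(x,z)$. So we obtain a routing whose congestion is at most eight times the original one. ∎

**Proposition 6.2.** *We have $\mathrm{dw}(H)=O(\gamma\log\gamma)$.*

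*Proof.* Fix $\pi$, and consider the following game.

The maximizer chooses $s:\mathcal E\to\mathbb R_{\ge0}$ of total weight $\gamma$. This defines $\ell(v)=\sum_{e\ni v}s(e)$, with $\|\ell\|\le\gamma$. For each pair $(u,v)$, the minimizer either pays $1$, or chooses a path $P$ from $u$ to $v$ and pays $\ell(P)=\sum_es(e)|P\cap e|$. Payments are averaged over $\pi\times\pi$.

A mixed strategy of the minimizer is a partial routing. Against it, the maximizer can obtain $1-\Pr[\Omega]$ plus $\gamma$ times the congestion. By Lemma 6.1, this is at least $1/8$. By minimax, some $s$ satisfies
$$\mathbb E_{u,v}\min\{1,\min_P\ell(P)\}\ge1/8.$$

Give each edge $uv$ the length $(\ell(u)+\ell(v))/2$, and let $\rho$ be the shortest-path distance truncated at $1$. For a path $P$ from $u$ to $v$, the value $\ell(P)$ is its length plus $(\ell(u)+\ell(v))/2$. So $(\ell,\rho)$ is a $\pi$-spread of weight $\gamma$. Apply Lemmas 5.4 and 5.5. ∎

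**Lemma 6.3 (Embedding).** *Let $\Gamma$ be a graph with $k\le2\gamma$ edges and no isolated vertices. There are $s\ge1$ and nonempty connected sets $Z_{x,j}\subseteq V$, for $x\in V(\Gamma)$ and $1\le j\le s$, such that:*

1. *for each edge $xx'$ of $\Gamma$, some scope meets all $2s$ sets $Z_{x,j}$ and $Z_{x',j}$;*
2. *every scope $e$ satisfies $\sum_{x,j}|Z_{x,j}\cap e|\le65s$.*

*Proof.* Take a routing $P$ of congestion $1/\gamma$ whose ends have distribution $\pi$. By taking shortcuts, assume that $P$ is induced. Then $|P\cap e|\le2$ for every scope.

We choose scopes $e_1,\dots,e_k$ and disjoint events $\Omega_1,\dots,\Omega_k$, each of probability $1/(16\gamma)$, such that $P$ meets $e_i$ on $\Omega_i$. At each stage, the unused event has probability at least $7/8$. By Lemma 6.1, there is a scope such that the unused event occurs and $P$ meets that scope with probability at least $1/(16\gamma)$. Take a subevent of exactly this probability.

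Define a random walk $P_i$ as follows. Draw $P$ conditioned on $\Omega_i$, and follow it from a vertex of $e_i$ to its last vertex $v$. Continue along a fresh copy of $P$ conditioned to start at $v$. Since the ends of a routing are independent, the last vertex of $P_i$ has distribution $\pi$.

Fix a scope $e$. The events $\Omega_i$ are disjoint, so the first parts contribute at most $16\gamma\,\mathbb E|P\cap e|\le16$ to $\sum_i\mathbb E|P_i\cap e|$. For the same reason, the $k$ distributions of $v$ sum to at most $16\gamma\pi$. So the second parts also contribute at most $16$. Hence
$$\sum_i\mathbb E|P_i\cap e|\le32.$$

Number the edges of $\Gamma$ from $1$ to $k$. For a vertex $x$ of $\Gamma$, draw $z\sim\pi$. Then draw $P_i$ conditioned to end at $z$, for each edge $i$ incident with $x$. The union $Z_x$ of these walks is connected and meets each corresponding $e_i$. Since every edge has two ends, $\sum_x\mathbb E|Z_x\cap e|\le64$.

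Take $s$ independent copies of the family $(Z_x)$. There are finitely many scopes, so by the law of large numbers, condition 2 holds with positive probability for large $s$. ∎

## VII. Two hypergraphs on the cube

Let $Q_d$ be the $d$-dimensional cube, with $n=2^d$ vertices. For a set $U$ of vertices, $\partial U$ denotes the set of edges leaving $U$. Call $U$ *central* if $n/3\le|U|\le2n/3$.

We need the robust form of Talagrand's inequality [22] due to Khot, Minzer and Safra [15]. We include the usual semigroup argument.

**Lemma 7.1.** *Let $U$ be central. Assign each edge of $\partial U$ to one of its ends, and let $a_v$ be the number of edges assigned to $v$. Then $\sum_v\sqrt{a_v}\ge n/8$.*

*Proof.* Work on $\{-1,1\}^d$ with the uniform measure. Let $\chi=1_U$, and let $D_i$ be half the difference in coordinate $i$. Put $T_t\chi(x)=\mathbb E\chi(y)$, where the $y_i$ are independent signs with means $tx_i$. Fourier expansion gives
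$$\operatorname{Var}\chi=\int_0^1\frac1t\sum_i\langle D_i\chi,D_iT_t\chi\rangle\,dt.$$
We also have
$$D_iT_t\chi(x)=\frac t{\sqrt{1-t^2}}\;\mathbb E\Big[\chi(y)\frac{y_i-tx_i}{\sqrt{1-t^2}}\Big].$$
By Bessel's inequality, $\sum_i(D_iT_t\chi(x))^2\le t^2/(1-t^2)$.

Each edge of $\partial U$ in direction $i$ contributes at most $|D_iT_t\chi(v)|/n$ to the sum of inner products, where $v$ is either end. Group the edges by their assigned ends and apply Cauchy–Schwarz. This gives
$$\frac29\le\operatorname{Var}\chi\le\frac1n\sum_v\sqrt{a_v}\int_0^1\frac{dt}{\sqrt{1-t^2}}<\frac{1.6}{n}\sum_v\sqrt{a_v}.\qquad∎$$

We define two hypergraphs.

- The vertices of $L_d$ are the edges of $Q_d$. Its scopes are the *stars*, each consisting of the $d$ edges at one cube vertex.
- The vertices of $M_d$ are the incidences between vertices and edges of $Q_d$. Its scopes are the stars, now consisting of the $d$ incidences at one cube vertex, and the pairs of incidences of one edge.

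**Upper bounds.** Split $Q_d$ recursively into halves, choosing one direction for each subcube. Give a subcube $U$ the bag consisting of $\partial U$ and the edges that cross its split. This is a tree decomposition of $L_d$ whose leaves are the stars. Replacing each edge by its two incidences gives a tree decomposition of $M_d$.

Every bag is covered by the splits on one branch. So if the split of each $j$-dimensional subcube costs at most $2^j/j$, then every bag costs at most
$$\sum_{j\le d}2^j/j=O(n/d).\tag{5}$$

**Lower bounds.** Given any tree decomposition of $L_d$ or $M_d$, attach a new leaf for each star, and make the tree subcubic by duplicating bags. Some tree edge splits these $n$ leaves into a central set $U$ and its complement. For $L_d$, a bag at this tree edge contains $\partial U$. For $M_d$, it contains an incidence of every edge of $\partial U$.

**Proposition 7.2.** *We have $\mathrm{adw}(M_d)=O(n/d)$ and $\mathrm{subw}(M_d)=\Omega(n/\sqrt d)$.*

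*Proof.* A fractional independent set gives total weight at most $2^j$ to the incidences in a $j$-dimensional subcube. Some direction receives at most $2^j/j$ of this weight. Now apply (5).

For the lower bound, let $h(X)$ be half the number of stars that $X$ meets. This function is monotone and submodular, and it is at most $1$ on scopes. In the bag $X$ found above, assign each edge of $\partial U$ to an end whose incidence lies in $X$. Since $a_v\le d$, Lemma 7.1 gives $2h(X)\sqrt d\ge n/8$. ∎

**Proposition 7.3.** *We have $\mathrm{subw}(L_d)=O(n/d)$ and $\#\mathrm{subw}(L_d)=\Omega(n/\sqrt{d\log d})$.*

*Proof.* Let $h$ be admissible for $\mathrm{subw}$. Write $I(U)$ for the set of edges incident with $U$. If a subcube has halves $U_0,U_1$, then (2) gives
$$h(I(U_0))+h(I(U_1))\ge h(I(U_0\cup U_1))+h(\text{edges between }U_0\text{ and }U_1).$$
Take a $j$-dimensional subcube and split it completely, using its directions in a fixed order. Sum these inequalities. The terms $h(I(\cdot))$ of the intermediate subcubes cancel. By subadditivity,
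$$2^j\ge\sum_v h(I(\{v\}))\ge\sum_i h(\text{edges of the subcube in direction }i).$$
So some direction costs at most $2^j/j$, and (5) applies.

For the lower bound, let $X$ be a set of cube edges and let $r\ge2$. Call a cube vertex *high* if at least $r$ edges of $X$ contain it. Define
$$\eta_r(X)=\frac1r\,\big|\{\text{edges of $X$ with no high end}\}\big|+\big[\text{$X$ has a high vertex}\big].$$
We always have $\eta_r(X)\le|X|/r$, with equality if there is no high vertex. For a subset $Z$ of a star, $\eta_r(Z)=\min\{|Z|/r,1\}$. We claim that
$$\eta_r(X\cup Y)+\min\{|X\cap Y|/r,\,1\}\le\eta_r(X)+\eta_r(Y).\tag{6}$$
There are three cases, up to symmetry.

- If both sets have high vertices, then the first summand of $\eta_r$ is subadditive and the second saves $1$.
- If only $X$ has one, then $\eta_r(X\cup Y)\le\eta_r(X)+|Y\setminus X|/r$ and $\eta_r(Y)=|Y|/r$.
- If neither has one, use $\eta_r(X\cup Y)\le|X\cup Y|/r$.

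Let $k=\lfloor\log_2d\rfloor+1$, and put
$$\eta(X)=\frac{|X|}d+\frac1k\sum_{j=1}^k\eta_{2^j}(X),\qquad h(X)=\frac12\min_{X'\supseteq X}\eta(X').$$
The function $h$ is monotone, vanishes on $\emptyset$, and is at most $1$ on stars. Suppose that $Z=X\cap Y$ lies in a star, and let $X',Y'$ attain the minima for $X,Y$. By (6),
$$\eta(X'\cup Y')+\eta(Z)\le\eta(X')+\eta(Y').$$
This implies (2) for $X,Y$. So $h$ is admissible for $\#\mathrm{subw}$.

Now let $X\supseteq\partial U$ with $U$ central, and write $d_v$ for the degree of $v$ in $X$. Assign each edge of $\partial U$ to an end of larger degree. Suppose that an edge is assigned to $v$, and let $r$ be the least power of two above $d_v$. Then $r\le2^k$, and the edge contributes $1/r\ge1/(2d_v)$ to $\eta_r(X)$. By the arithmetic–geometric mean inequality and Lemma 7.1,
$$\eta(X)\ge\sum_{v:\,d_v>0}\Big(\frac{d_v}{2d}+\frac{a_v}{2kd_v}\Big)\ge\sum_v\sqrt{\frac{a_v}{dk}}\ge\frac n{8\sqrt{dk}}.$$
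Hence every tree decomposition has a bag of $h$-value at least $n/(16\sqrt{dk})$. ∎

## VIII. Proofs of main theorems

*Proof of Theorem 4.5.* Part 1 follows from (3) and Proposition 5.6.

For $a=\mathrm{adw}(M_d)$, Proposition 7.2 gives $a\sqrt{\log a}=O(n/\sqrt d)$, and hence part 2. For $w=\mathrm{subw}(L_d)$, Proposition 7.3 gives $w\sqrt{\log w/\log\log w}=O(n/\sqrt{d\log d})$, and hence part 3. In both families the smaller width is unbounded, by part 1. ∎

### A. Representation

Consider a frame with at most $m$ vertices and degree width $k$, with a relation $R_e$ of size at most $N$ on each scope. Choose a type $\tau_e$ for each scope. A *$\tau$-solution* is an assignment whose restriction to each $e$ lies in $R_e^{\tau_e}$. Every assignment satisfying all the $R_e$ is a $\tau$-solution for exactly one $\tau$.

The functions $g^{\tau_e}$ form a rational profile $g$. Exhaustive search therefore finds a tree decomposition of $b_g$-width at most $k$. This search does not depend on $\mathbf B$.

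In the formulas below, conjunctions are bracketed from the left.

**Lemma 8.1.** *For each set $L$ with $b_g(L)\le k$, one can compute a pp-formula $\delta_L$ over the degree classes whose free variables are $L$. It holds on every $\tau$-solution, and all its tables have size at most $N^{k+1}$.*

*Proof.* Take an optimal derivation for $L$. For the step $(v_i,e_i,Z_i)$, let $\beta_i$ be the atom $R_{e_i}^{\tau_{e_i}}(e_i)$ with its variables outside $Z_i\cup\{v_i\}$ existentially quantified. Let $\delta_L$ be $\beta_1\wedge\beta_2\wedge\cdots$ with its free variables outside $L$ existentially quantified.

By Lemma 3.2, adding $\beta_i$ multiplies the table size by at most $N^{1/m}$ times $N$ to the cost of the step. There are at most $m$ steps. All other subformulas are atoms or projections. ∎

*Proof of Theorem 4.1.* By (1), it suffices to treat one term $(\mathbf A,S)$. Let $k$ and $k^c$ be the degree widths of its frame and its contracted frame. Proposition 5.6 gives $k=O(w\sqrt{\log w})$ and $k^c=O(w^c\sqrt{\log w^c})$.

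*Step 1: frontiers.* For each frontier $F$, we construct an ep-formula $\theta_F$ that defines the set of restrictions to $F$ of homomorphisms $\mathbf A\to\mathbf B$.

Fix $\tau$ for the full frame, and take the corresponding decomposition, with bags $W_t$. Root it at a bag $W_r$ containing the clique $F$. Define recursively
$$\theta_t=\delta_{W_t}\wedge\bigwedge_{e\subseteq W_t}R_e^{\tau_e}(e)\wedge\bigwedge_{t'\text{ child of }t}\exists(W_{t'}\setminus W_t)\,\theta_{t'}.$$
Then $\exists(W_r\setminus F)\,\theta_r$ defines the restrictions of the $\tau$-solutions to $F$. Each partial conjunction has its table inside that of $\delta_{W_t}$. So all tables have size at most $N^{k+1}$.

Let $\theta_F$ be the disjunction of these formulas over all $\tau$. Its tables have size at most $f(\phi)N^{k+1}$. Overlaps between the disjuncts do no harm, because nothing is being counted yet.

*Step 2: answers.* An assignment on $S$ is an answer if and only if it satisfies all the relations $R^c_e$ and all the formulas $\theta_F$. Necessity is clear. For sufficiency, the relations $R_e^c$ enforce the atoms within $S$, and each $\theta_F$ supplies values for the $\exists$-components with frontier $F$. No atom meets two different $\exists$-components, so these values can be combined.

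Fix $\tau$ for the contracted frame. Make its decomposition nice, with empty bags at the root and the leaves. The new bags are subsets of the old ones. Let $\chi_t$ be the conjunction of $\delta_{W_t}$, the atoms $(R^c_e)^{\tau_e}(e)$ with $e\subseteq W_t$, and the formulas $\theta_F$ with $F\subseteq W_t$. Following [8, Section III], put
$$\psi_t=\begin{cases}C(\chi_t,\emptyset)&\text{at a leaf},\\ (E\{v\}\psi_{t'})\times C(\chi_t,W_t)&\text{if $t$ introduces }v,\\ P\{v\}\psi_{t'}&\text{if $t$ forgets }v,\\ \psi_{t'}\times\psi_{t''}&\text{at a join},\end{cases}$$
where $t'$ and $t''$ denote children of $t$. The connectedness property of tree decompositions ensures the conditions on closed variables.

By induction, $\psi_t$ counts the extensions to the variables below $t$ that satisfy $\chi_u$ at all leaf and introduce nodes $u$ in the subtree of $t$. Scopes and frontiers are cliques of $G[S]$, so each is checked at such a node. Thus the root sentence counts the answers that are $\tau$-solutions. Sum these sentences over $\tau$.

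The tables of $C(\chi_t,W_t)$ and $\psi_t$ have size at most $N^{k^c+1}$, and $E\{v\}$ costs one further factor of $N$. This bounds the ♯-load. Step 1 and Lemma 8.1 bound the remaining tables. Observation 3.1 gives the running time. ∎

### B. Reduction

Let $(\mathbf A,S)$ be a term of $\phi$, and let $c:\mathbf B\to\mathbf A$ be a homomorphism. A *coloured answer* is the restriction to $S$ of a homomorphism $h:\mathbf A\to\mathbf B$ with $c\circ h=\mathrm{id}$. The next lemma uses the interpolation arguments of [6, 7, 9].

**Lemma 8.2.** *The coloured answers can be counted in time $f(\phi)\|\mathbf B\|^{O(1)}$ with an oracle for $|\phi(\cdot)|$.*

*Proof.* By the independence theorem, we can find structures $\mathbf C_j$ such that the square matrix $(|\phi_i(\mathbf C_j)|)$ is invertible. Since
$$|\phi(\mathbf B\times\mathbf C_j)|=\sum_ic_i\,|\phi_i(\mathbf C_j)|\,|\phi_i(\mathbf B)|,$$
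the oracle lets us count the answers of each term on any structure.

For $v\in S$, replace each element of colour $v$ by $z_v$ copies, lifting tuples in all possible ways. Put $z_v=1$ for $v\notin S$. The number of answers of $(\mathbf A,S)$ becomes
$$\sum_t\prod_{v\in S}z_{c(t(v))},$$
where $t$ ranges over its answers on $\mathbf B$. Interpolate using $1\le z_v\le|S|+1$, and extract the coefficient of $\prod_{v\in S}z_v$. It counts the answers $t$ for which $c\circ t$ permutes $S$.

Let $h$ extend such an answer. Some power of $c\circ h$ fixes $S$ pointwise. Since the term is a core, $\alpha=c\circ h$ is an automorphism, and $h\circ\alpha^{-1}$ gives a coloured answer. So these $t$ are exactly the maps $t_0\circ\sigma$, where $t_0$ is a coloured answer and $\sigma$ is a permutation of $S$ induced by an automorphism of $\mathbf A$. The expression is unique, since $\sigma=c\circ t$. Divide by the number of such permutations. ∎

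*Proof of Theorem 4.2.* By (3) and Proposition 6.2, a frame of submodular width $w$ has $\gamma=\Omega(w/\log w)$. For large $C$, Lemma 6.3 therefore embeds $\Gamma$ in the frame of some term $(\mathbf A,S)$.

Under the second hypothesis, we embed $\Gamma$ in the contracted frame. This is also an embedding in the full frame, with all sets $Z_{x,j}$ inside $S$. In either case, exhaustive search finds an embedding from $\phi$ and $\Gamma$.

*Digits.* Encode each value of the CSP by $s$ digits from an alphabet of size $q=\lceil n^{1/s}\rceil$. A variable $v\in A$ *stores* the $j$th digit of $x$ if $v\in Z_{x,j}$. An assignment to a set of digits is *admissible* if, whenever it contains all the digits of a constraint, they encode an allowed pair. The *ordinary values* of $v$ are the admissible assignments to the digits that it stores.

Atoms can enforce agreement along edges of the Gaifman graph. For the edges added on frontiers, we let the quantified variables witness disagreement, and then subtract. Related uses of complementation appear in [10, 11].

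A *token* for an $\exists$-component is a tuple $(u,u',d,a,a')$. Here $u,u'$ lie in its frontier, both store the digit $d$, and $a\ne a'$ are letters. A quantified variable may take an ordinary value or a token of its component. Variables in $S$ take ordinary values only.

*The structure.* The elements of $\mathbf B$ are the pairs $(v,\text{value of }v)$, coloured by $v$. For each atom with variable set $e$, add to its relation the tuples given by the following assignments on $e$.

- All values are ordinary, and they are restrictions of one admissible assignment to the digits stored in $e$.
- The set $e$ contains quantified variables, and all of them carry the same token $(u,u',d,a,a')$. If $u\in e$, its value gives $d$ the letter $a$. If $u'\in e$, its value gives $d$ the letter $a'$.

Condition 2 of Lemma 6.3 gives $\|\mathbf B\|\le f(\phi,\Gamma)\,q^{65s+2}$, which is at most $f(\phi,\Gamma)\,n^{67}$.

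*Subtraction.* Let $t$ assign values to $S$ and satisfy the atoms within $S$. For an $\exists$-component $K$, let $O_K$ say that $t$ extends to $K$ by ordinary values. Let $T_K$ say that two variables in the frontier of $K$ disagree on a digit.

Since $K$ is connected, an extension to $K$ uses either ordinary values throughout or one token throughout. An extension by a token exists exactly when $T_K$ holds.

For a set $I$ of $\exists$-components, obtain $\mathbf B_I$ by deleting the ordinary values of their variables. Its number of coloured answers is
$$\sum_t\ \prod_{K\in I}[T_K]\prod_{K\notin I}[T_K\vee O_K].$$
Lemma 8.2 computes this number; it is zero if $\mathbf B_I$ is empty. Summing over $I$ with signs $(-1)^{|I|}$ gives
$$\sum_t\prod_K[O_K\wedge\neg T_K].\tag{7}$$

Thus (7) counts the restrictions to $S$ of the ordinary assignments on $A$ that agree along every edge of $G$ and are admissible on every scope. The sets $Z_{x,j}$ are connected, so such an assignment gives each digit a single letter. By condition 1 of Lemma 6.3, these assignments correspond bijectively to the solutions of the CSP.

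Hence (7) is positive exactly when the CSP has a solution. If all the sets $Z_{x,j}$ lie in $S$, then $t$ determines the solution, and (7) is the number of solutions. ∎

### C. Classification

*Proof of Theorem 4.3.* Part 1 follows from Theorem 4.1.

The ordered $k$-cliques of a graph are the solutions of a binary CSP on $K_k$. If $w$ is unbounded, enumerate $\Phi$ while searching for an embedding of $K_k$ in the frame of a term. The search succeeds and depends only on $k$. The proof of Theorem 4.2 then reduces $p$-Clique to $\mathsf{count}(\Phi)$. If $w^c$ is unbounded, the same argument with contracted frames reduces $p$-#Clique to $\mathsf{count}(\Phi)$.

It remains to reduce $\mathsf{count}(\Phi)$ to $p$-Clique when $w^c$ is bounded. Run Step 2 in the proof of Theorem 4.1 without computing the tables of the formulas $\theta_F$. We only need to test $\theta_F$ on the polynomially many tuples in the tables of the $\delta_{W_t}$.

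Each test asks whether an assignment on $F$ extends to a homomorphism. This is a clique problem. Take a vertex for each atom and each tuple that matches it and is consistent with the assignment. Join two vertices if they belong to different atoms and agree on shared variables. Ask for a clique with one vertex per atom. ∎

*Proof of Corollary 4.4.* Bounded $w$ implies the degree counting condition, by Theorem 4.1. That condition implies tractability, by Observation 3.1. Tractability implies bounded $w$, by Theorem 4.3 and the assumption $\mathrm{FPT}\neq\mathrm W[1]$.

Finally, a quantifier-free conjunction of atoms is its own unique term. Its frame is its hypergraph with the singletons added, and adding singletons does not change submodular width. ∎
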